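# Subconvexity for Rankin–Selberg $L$-functions on $\mathrm{GL}_n\times\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we prove subconvex bounds for $L$-functions on $\mathrm{GL}_n\times\mathrm{GL}_n$ over $\mathbb Q$, and on $\mathrm{GL}_n\times \mathrm{GL}_m$ when $m\mid n$. Away from conductor dropping, one estimate covers the $t$-, spectral and depth aspects, and level aspects such as simple supercuspidal ramification at a growing prime. Both forms may vary. We also prove subconvexity for twists by characters of smooth squarefree modulus. No form of the Ramanujan conjecture is assumed.

## 1. Introduction

### Previous results

The convexity bound is $L(\frac12,\pi\times\sigma)\ll C(\pi\times\sigma)^{1/4+\varepsilon}$, where $C$ is the analytic conductor. In general only logarithmic improvements are known [ST]. Power savings are known in the following cases.

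* **Low rank.** For $\mathrm{GL}_2$ and $\mathrm{GL}_2\times\mathrm{GL}_2$ see [MV, BJN, HY]. Yang [Y2] recently proved the Weyl bound for $\mathrm{GL}_2$ forms with simple supercuspidal ramification. Munshi [M] treated character twists on $\mathrm{GL}_3$.
* **Standard $L$-functions.** Nelson [N1] treated $\mathrm{GL}_n$ in the spectral aspect with uniform parameter growth. Hu and Nelson [HN2] added a level aspect which includes twists of square conductor.
* **Consecutive ranks.** For $\mathrm U_{n+1}\times \mathrm U_n$ see [N2, Ma, HN1]. Yang [Y1] treated $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ in archimedean aspects, with the $\mathrm{GL}_n$ form fixed. He obtained the best known $t$-aspect saving for general $\mathrm{GL}_n$, namely $\frac1{4(n+1)(3n-1)}$.

To our knowledge no subconvex bound was known for general cusp forms on $\mathrm{GL}_n\times\mathrm{GL}_n$ with $n\geq3$, in any aspect. For $n\ge4$ we also know of no established bound for twists of $\mathrm{GL}_n$ by characters of squarefree modulus. (One was announced in arXiv:1903.07284, but the later paper [HN1, §1.2] treats the problem as open.)

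### New results

Let $n\ge3$. Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$. Let $\sigma$ be an isobaric sum of unitary cuspidal representations, of total degree $n$. All $L$-functions omit the archimedean factor.

Let $T\ge1$ bound the coordinates of the infinitesimal characters of $\pi_\infty$ and $\sigma_\infty$. Let $S$ be a finite set of primes outside which $\pi,\sigma$ are unramified. For $p\in S$ let $r_p\in\frac1n\mathbb Z_{>0}$ be an upper bound for the Moy–Prasad depths of $\pi_p,\sigma_p$, *whose numerator in lowest terms is odd*. Put
$$Q=T\prod_{p\in S}p^{1+r_p},\qquad R=T^{1/2}\prod_{p\in S}p^{\lceil r_p/2\rceil}\ \ge\ Q^{1/3}.$$

**Theorem A.** *We have*
$$L(\tfrac12,\pi\times\tilde\sigma)\ll_{n,\varepsilon}Q^{n^2/4+\varepsilon}\,R^{-1/(4n+8)}.$$

One always has $C(\pi\times\tilde\sigma)\ll Q^{n^2}$. The bound is subconvex unless the conductor drops below $Q^{n^2}$ by a power of $Q$. Taking $\tilde\sigma=\tau\boxplus\dots\boxplus\tau$ gives the following.

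**Corollary.** *Let $\tau$ be unitary cuspidal on $\mathrm{GL}_m$ with $m\mid n$, and put $\delta=\frac{m}{8n(n+2)}$.*

1. *If $\pi,\tau$ have bounded level and archimedean parameters at most $T$, then $L(\frac12,\pi\times\tau)\ll T^{nm/4-\delta+\varepsilon}$.*
2. *If $\chi$ has square conductor $q\ge 1$, then $L(\frac12+it,\pi\times\tau\times\chi)\ll_{\pi,\tau,\varepsilon}(q(1+|t|))^{nm/4-\delta+\varepsilon}$.*
3. *Let $\tau$ be fixed. Let $\pi$ have bounded archimedean parameters and conductor $q^{n+1}$, with $q$ squarefree and $\pi_p$ simple supercuspidal for $p\mid q$. Then $L(\frac12,\pi\times\tau)\ll q^{(n+1)m/4-2\delta+\varepsilon}$.*

For (3) take $r_p=1/n$. This gives subconvexity for the families of [Y2] in every higher rank, and it is new even for $m=1$. For $\mathrm{GL}_3\times\mathrm{GL}_3$, (2) gives the exponent $\frac94-\frac1{40}$. For $m=1$ the saving $\frac1{8n(n+2)}$ improves those of [N1] and [Y1].

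**Theorem B.** *Fix $\pi$ and $\sigma$. Let $\chi$ be a primitive character of squarefree modulus $q=q_1q_2$, and put $Y=(q_2/q_1)^{n/2}$. Then*
$$L(\tfrac12,\pi\times\tilde\sigma\times\chi)\ll_{\pi,\sigma,\varepsilon}q^{n^2/4+\varepsilon}\big(Y^{-1/2}+Y^{1/2}q_2^{-1/4}+q_2^{-1/16}\big).$$
*In particular, if every prime factor of $q$ is at most $q^{1/(8n)}$, then*
$$L(\tfrac12,\pi\times\tilde\sigma\times\chi)\ll q^{\frac{n^2}4-\frac1{32}+\varepsilon},\qquad L(\tfrac12,\pi\times\chi)\ll q^{\frac n4-\frac1{32n}+\varepsilon}.$$

Quadratic characters are included. We do not treat twists of prime modulus, conductor dropping, or the case $m\nmid n$.

### Method

We bound the period $\int\varphi_1\bar\varphi_2\,\Theta_\Phi$, where $\Theta_\Phi(g)=\sum_{x\in\mathbb Q^n\setminus0}\Phi(xg)$. For suitable vectors, $\Phi$ is a small box times a linear phase. Then $\Theta_\Phi$, averaged over the centre, is an exponential sum over the points of a lattice in a tube. Bounding this sum trivially gives convexity. We find cancellation in it using Kloosterman sums. The Rankin–Selberg integral of $|\varphi_1|^2$ shows that degenerate lattices carry little mass. No trace formula is used.

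The use of periods follows [BR, MV]. The localized vectors go back to Howe and to [NV]. Lemma 4 is a version of [N1, Part 3], and Lemma 2(a) for odd integral depth is in [HN2]. Rankin–Selberg integrals are used to control mass in the cusp in [N1]. Our $\Phi$ generalizes the Schwartz function of [Y2, §3.2]. Section 6 uses the device of Kátai [K], and Section 8 is an operator-valued form of Heath-Brown's $q$-van der Corput method [H].

## 2. Preliminaries

Let $G=\mathrm{GL}_n$ act on row vectors, and let $P$ be the stabilizer of $e_n=(0,\dots,0,1)$. Let $N$ be the upper unipotent group, $\mathfrak n$ its Lie algebra, and $\mathfrak b$ the upper triangular matrices. Let $f$ be the matrix with ones just below the diagonal and zeros elsewhere. Write $e(x)=e^{2\pi ix}$. Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$, and put $\psi(u)=\psi(\sum u_{i,i+1})$ on $N$.

Put $\Pi_1=\pi$, $\Pi_2=\sigma$ and $L(s)=L(s,\pi\times\tilde\sigma)$. Removing the factors in $S$ gives $L^S(s)=\sum\lambda(m)m^{-s}$. We write $X\preccurlyeq Y$ for $X\ll_{n,\varepsilon}Q^{O(\varepsilon)}Y$. Note that $O_\varepsilon(1)^{|S|}\preccurlyeq1$. At a cost $\preccurlyeq1$ we assume that $2\in S$, that $T\ge Q^\varepsilon$, and that $T$ is large.

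We use the following standard facts.

**(F1)** Let $\Pi$ be an irreducible generic unitary representation of $G(\mathbb Q_v)$. The norm $\|W\|^2=\int_{N\backslash P}|W|^2$ on its Whittaker model is $G$-invariant [Be, Ba]. Every smooth $(N,\psi)$-equivariant function on $P$ with compact support modulo $N$ is the restriction of some $W$ [J].

At $v\in S\cup\{\infty\}$ we normalize measures by $|\det g|\,dg=dp\,dx$, where $x=e_ng$ and $dp$ is right invariant. Thus
$$\int_{N\backslash G}|W(g)|^2\Phi(e_ng)|\det g|\,dg=\|W\|^2\int\Phi.$$

**(F2)** [JPSS, C] Put $\Psi(s,W,W',\Phi)=\int_{N\backslash G}WW'(g)\Phi(e_ng)|\det g|^sdg$. For unramified data this is the local $L$-factor. With $\widetilde W(g)=W(w\,{}^tg^{-1})$ and $w$ the long Weyl element,
$$\Psi(1-s,\widetilde W,\widetilde W',\hat\Phi)=\pm\gamma_p(s)\Psi(s,W,W',\Phi).$$
The local $L$-factors are holomorphic for $\Re s\ge1$. The function $L^S$ has finite order and at most two poles. These are simple and lie on $\Re s\in\{0,1\}$. Finally $L^S(s)=\prod_{v\in S\cup\{\infty\}}\gamma_v(s)\cdot\overline{L^S(1-\bar s)}$.

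**(F3)** [L] The series $L^S(s,\Pi_i\times\tilde\Pi_j)$ converge absolutely and are $\preccurlyeq1$ on $\Re s=1+\varepsilon$. Consequently $L(\frac12)\preccurlyeq C(\pi\times\tilde\sigma)^{1/4}$.

**(F4)** [Sh] Twist the cuspidal constituents of $\sigma$ by $|\det|^{i\tau_j}$ with generic real $\tau_j$. Then Eisenstein series realize $\sigma$ in automorphic forms, with nonzero Whittaker coefficient.

Our bounds are uniform for small $\tau_j$. By continuity we may therefore assume that $\sigma$ itself is realized in this way.

## 3. Test vectors at a prime

Fix $p\in S$, and write $r=r_p$ and $\rho=1+r$. For $X\in M_n(\mathbb Q_p)$ put
$$\nu(X)=\min_{i,j}\big(v_p(X_{ij})+(j-i)\rho\big).$$
Then $\nu(XX')\ge\nu(X)+\nu(X')$. For a column vector $c$ put $\nu(c)=\nu(ce_n)$.

Let $\mathfrak g_s=\{\nu\ge s\}$, $\mathfrak g_{s+}=\{\nu>s\}$ and $G_{s+}=1+\mathfrak g_{s+}$. The dual of $\mathfrak g_{s+}$ under $\psi(\operatorname{tr}XX')$ is $\mathfrak g_{-1-s}$. Since $r$ has odd numerator, $\nu$ never takes the value $r/2$. Put $J=G_{r/2+}=1+\mathfrak g_{r/2}$.

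**Lemma 1.** *An irreducible generic $\Pi$ of depth at most $r$ has a Whittaker function $W$ with $W(1)=1$ and*
$$W(g(1+X))=\psi(\operatorname{tr}\xi X)\,W(g)\qquad(X\in\mathfrak g_{r/2}),$$
*where $\xi=f+ce_n$ for some column $c$ with $\nu(c)\ge-\rho$.*

*Proof.* Let $\ell$ be the Whittaker functional. The spaces $\Pi^{G_{y,r+}}$, for $y$ in the building, span $\Pi$. So $\ell$ is nonzero on one of them. Translating by $N$, we may take $y$ in the standard apartment, so that
$$G_{y,r+}=1+\{X:v_p(X_{ij})+y_i-y_j>r\}.$$
The character $\psi$ must be trivial on $N\cap G_{y,r+}$, which forces $y_i-y_{i+1}\le\rho$. Hence the lower triangular part of $G_{r+}$ lies in $G_{y,r+}$. Also $\psi$ is trivial on $N\cap G_{r+}$. By the Iwahori factorization, averaging a $G_{y,r+}$-fixed vector over $G_{r+}$ does not change the value of $\ell$. Thus $\ell\neq0$ on $\Pi^{G_{r+}}$.

The group $J/G_{r+}\cong\mathfrak g_{r/2}/\mathfrak g_{r+}$ is abelian. So $\ell$ is nonzero on an eigenvector, with character $\psi(\operatorname{tr}\xi X)$ and $\nu(\xi)\ge-\rho$. This character agrees with $\psi$ on $N\cap J$, so we may take $\xi\in f+\mathfrak b$.

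Let $u$ be the matrix whose $j$-th column is the first column of $\xi^{j-1}$. Then $u\in N$ and $\nu(u^{\pm1})\ge0$, so $u$ normalizes $J$. Moreover $u^{-1}\xi u$ has the form $f+ce_n$. Translate the eigenvector by $u^{-1}$. ∎

Let $Y_k\subset N$ be the subgroup whose off-diagonal entries lie in column $k$.

**Lemma 2.** *Let $F$ be a function on $P(\mathbb Q_p)$ with $F(g(1+X))=\psi(\operatorname{tr}fX)F(g)$ for $1+X\in P\cap J$.*

*(a) If $F$ is left $(N,\psi)$-equivariant, then it is supported on $N(P\cap J)$.*

*(b) If for some $2\le l\le n$ it is left invariant under $Y_l$ and left $\psi$-equivariant under $Y_{l+1},\dots,Y_n$, then $F=0$.*

*Proof.* We have $P=Y_n\mathrm{GL}_{n-1}$. We descend from $k=n$. Suppose $F(g)\ne0$ with $g\in\mathrm{GL}_{k-1}$. View $u\in Y_k\cap J$ as a column vector, and compute $F(gu)$ using left and right equivariance.

If $F$ is left $Y_k$-invariant, we get $\psi(u_{k-1})=1$. This is false, since $u_{k-1}=1/p$ is allowed.

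Otherwise we get $\psi((e_{k-1}g-e_{k-1})u)=1$ for all such $u$. By duality this says that $e_{k-1}g=e_{k-1}j$ for some $j\in J\cap\mathrm{GL}_{k-1}$. So $gj^{-1}\in Y_{k-1}\mathrm{GL}_{k-2}$, and we continue with $k-1$. ∎

Apply Lemma 1 to $\Pi_{1,p}$ and $\Pi_{2,p}$, obtaining $W_i$ and $c_i$. Put $c=c_1-c_2$. We have $e_nJ=e_n+\mathcal L_p$, where
$$\mathcal L_p=\bigoplus_{i=1}^n p^{\lceil r/2+(n-i)\rho\rceil}\mathbb Z_p.$$
Define
$$\Phi_p(x)=1_{\mathcal L_p}(x-e_n)\,\psi(-(x-e_n)c).$$
By Lemma 2(a), $W_1=W_2$ on $P$, and
$$W_1(g)\overline{W_2(g)}\,\Phi_p(e_ng)=1_{NJ}(g).\tag{1}$$

Let $d$ be the denominator of $r$. Modulo 1, the numbers $r/2+j\rho$ with $0\le j<n$ are equidistributed among the odd multiples of $1/(2d)$. So rounding them up adds $n/2$ in total, and
$$\operatorname{vol}\mathcal L_p=p^{-\rho n^2/2}.\tag{2}$$

The dual lattice $\mathcal L_p^*$ consists of the columns with $\nu>-1-r/2$. Put $k_p=\lceil r/2\rceil$, and let $p^{k_p'}$ be the order of $c$ modulo $\mathcal L_p^*$. Then $k_p'\le k_p$.

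**Lemma 3.** *Let $a$ be the conductor exponent of $\pi_p\times\tilde\sigma_p$, and $b$ the degree of its Euler factor. Then $a+b\le n^2\rho-(k_p-k_p')$. Also $\gamma_p(s)\ll_\varepsilon p^{\rho n^2/2+O(\varepsilon\rho)}$ on $\Re s=-\varepsilon$.*

*Proof.* By (1), $\Psi(s,W_1,\overline{W_2},\Phi_p)$ is a nonzero constant. The expansion of $\gamma_p(s)$ in $p^{s-1}$ starts in degree $-a-b$. By (F2) there is $g$ with $v_p(\det g)=-a-b$ and $\widetilde W_1(g)\hat\Phi_p(e_ng)\ne0$.

Put $h=w\,{}^tg^{-1}$ and $y={}^t(e_ng)$, so that $y$ is the first column of $h^{-1}$. Since $W_1(h)\ne0$, the left and right characters of $W_1$ agree on $N\cap hJh^{-1}$. By duality $h\xi h^{-1}\in f+\mathfrak b$ for some $\xi$ with $\nu(\xi)\ge-\rho$. Therefore
$$\det(y,\xi y,\dots,\xi^{n-1}y)=\det h^{-1}=\pm\det g.$$
Taking valuations gives $a+b\le n^2\rho-n(\nu(y)+\rho)$.

Now $y\in\pm c+\mathcal L_p^*$. So $\nu(y)+\rho\geq 0$, and also $\nu(y)+\rho>r/2-k_p'>k_p-k'_p-1$. As $n(\nu(y)+\rho)$ is an integer, it is at least $k_p-k_p'$.

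For the second claim, note that the $b$ inverse roots of the Euler factor have modulus less than $p$. At most half of them have modulus above 1, because the Langlands parameter is isomorphic to its conjugate dual. So $\gamma_p(s)\ll_\varepsilon p^{(a+b)/2+O(\varepsilon\rho)}$. ∎

## 4. Test vectors at infinity

Let $\Pi$ be $\pi_\infty$ or $\sigma_\infty$, with infinitesimal character $(\mu_j)$. Put $\hbar=1/(2\pi iT)$ and $\hat X=\hbar\,\Pi(X)$. We first use the Whittaker model for $\psi_T(u)=e(T\sum u_{i,i+1})$, with $\ell(W)=W(1)$.

Let $B'$ be the lower triangular subgroup of $P$, so that $NB'$ is open in $P$. Fix a nonzero bump function $U'$ on $\operatorname{Lie}B'$. By (F1) we may choose $W$ whose restriction to $P$ is supported in $NB'$ and satisfies
$$W(u(1+Y))=\psi_T(u)\,U'(T^{1/2}Y)\qquad(u\in N,\ Y\in\operatorname{Lie}B').$$

**Lemma 4.** *There is a real column $c\ll1$ with the following properties.*

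*(a) The characteristic polynomial of $\xi=f+ce_n$ is $\prod_j(z-\hbar\mu_j)+O(T^{-1/2})$, coefficientwise.*

*(b) For $|x|\le T^{-1/2-\varepsilon}$ we have*
$$\Pi(1+{}^te_nx)W=e(Txc)\,(W+W'+W'').$$
*Here $W'|_P$ is supported in the support of $W|_P$, $\|W'\|\ll T^{-\varepsilon}\|W\|$, and $\|W''\|\ll_B T^{-B}\|W\|$ for any prescribed $B$.*

*Proof. Step 1.* We claim that $\ell\circ\hat X=\ell\circ D_X$. Here $D_X$ is linear in $X$, and for bounded $X$ it is a polynomial of bounded degree and bounded coefficients in the $\hat E_{ij}$ with $E_{ij}\in\operatorname{Lie}B'$.

Treat $\hbar$ as a variable of weight 1, and give $\hat E_{ij}$ weight $1+i-j$. The relations $[\hat X,\hat Y]=\hbar\widehat{[X,Y]}$ are homogeneous. Let $\mathcal M$ be the quotient of the resulting algebra by the right ideal generated by the elements $\hat X-\operatorname{tr}fX$, $X\in\mathfrak n$. By Poincaré–Birkhoff–Witt, $\mathcal M$ is nonnegatively graded. Moreover $\mathcal M/\hbar\mathcal M$ is the ring of polynomials in $\zeta\in f+\mathfrak b$, via $\hat X\mapsto\operatorname{tr}\zeta X$.

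This ring is generated by the entries outside the last column and by $\operatorname{tr}\zeta,\dots,\operatorname{tr}\zeta^n$. Indeed, the only last-column entries occurring in $\operatorname{tr}\zeta^k-k\zeta_{n+1-k,n}$ have weight less than $k$. By induction on the weight, $\mathcal M$ is spanned over $\mathbb C[\hbar]$ by products of the central elements $\operatorname{tr}\hat E^k$ with monomials from $\operatorname{Lie}B'$.

Now specialize $\hbar$. The functional $\ell$ kills the right ideal, and $\operatorname{tr}\hat E^k$ acts by the bounded scalar $\sum(\hbar\mu_j)^k+O(1/T)$. This proves the claim.

*Step 2.* For $b\in B'$ and any smooth vector $W_0$,
$$(\hat XW_0)(b)=\ell\big(D_{\operatorname{Ad}(b)X}\,\Pi(b)W_0\big).$$
So near $1\in B'$, the element $\hat X$ acts as a differential operator $\sum a_\alpha(b)(T^{-1}\partial)^\alpha$. Its coefficients and all their derivatives are bounded.

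Define $\xi$ by $a_0(1)=\operatorname{tr}\xi X$. This equals $\operatorname{tr}fX$ on $\mathfrak n$ and vanishes on $\operatorname{Lie}B'$, so $\xi=f+ce_n$ with $c\ll1$. In the coordinate $T^{1/2}Y$, the operator $T^{1/2}(\hat X-\operatorname{tr}\xi X)$ still has bounded smooth coefficients on the support of $U'$. Hence, for bounded $X_j$,
$$\Big\|\prod_{j\le l}(\hat X_j-\operatorname{tr}\xi X_j)\,W\Big\|\ll_l T^{-l/2}\|W\|,\tag{3}$$
and on $P$ these vectors are supported in the support of $W$.

Since $\hat X$ is symmetric for real $X$, (3) gives $\Im c\ll T^{-1/2}$. We may therefore replace $c$ by its real part. Applying (3) to $\operatorname{tr}\hat E^k$ gives $\operatorname{tr}\xi^k=\sum(\hbar\mu_j)^k+O(T^{-1/2})$, which is (a).

*Step 3.* Write $1+{}^te_nx=\exp X$. Then $|X|\ll T^{-1/2-\varepsilon}$ and $T\operatorname{tr}\xi X=Txc+O(T^{-2\varepsilon})$. Expand the unitary operator $\exp(2\pi iT(\hat X-\operatorname{tr}\xi X))$ on $W$ by Taylor's formula, to order $B/\varepsilon$. Estimating the terms and the remainder by (3) gives (b). ∎

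Apply this to both representations, obtaining $W_1,W_2$ which agree on $P$. Put $c=c_1-c_2$. Fix a nonzero smooth $U\ge0$ supported in the unit ball of $\mathbb R^n$, and put
$$\Phi(e_n+x)=U(T^{1/2+\varepsilon}x)\,e(-Txc).$$
Let $\mathsf m$ be the pushforward under $|\det|$ of the measure
$$\Big(\|W_1\|^2\int|\Phi|\Big)^{-1}W_1\overline{W_2}(g)\,\Phi(e_ng)\,|\det g|\,dg\quad\text{on }N\backslash G.$$
Write $g=p(1+{}^te_nx)$ and use (b). Up to an error of total variation $O(T^{-B})$, we find that $\mathsf m$ equals a measure $\mathsf m_0$ with
$$\operatorname{supp}\mathsf m_0\subset1+O(T^{-1/2}),\qquad\int d\mathsf m_0=1+O(T^{-\varepsilon}),\qquad\int|d\mathsf m_0|\ll1.\tag{4}$$

To return to the standard character, let $\mathsf a=\operatorname{diag}(T^{n-1},\dots,T,1)$. Replace $W_i(g)$ by $W_i(\mathsf a^{-1}g\mathsf a)$ and $\Phi(x)$ by $\Phi(x\mathsf a)$. This does not change $\mathsf m$. The new function is
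$$\Phi_\infty(x)=U(x\mathsf d-v)\,e(\langle x\mathsf d-v,\eta\rangle),$$
where $\mathsf d=T^{1/2+\varepsilon}\mathsf a$, $v=e_n\mathsf d$ and $\eta=-T^{1/2-\varepsilon}\,{}^tc$. Note that $\det\mathsf d=T^{n^2/2+n\varepsilon}$.

Let $(\mu_i)$ and $(\mu_j')$ be the two infinitesimal characters. The archimedean conductor is $\asymp\prod_{i,j}(1+|\mu_i-\mu_j'|)$. By (a), the factors with $i=1$ have product $\ll T^n(|c|+T^{-1/2})$. Together with Lemma 3 this gives
$$C(\pi\times\tilde\sigma)\preccurlyeq Q^{n^2}R_0/R,\qquad\text{where } R_0=(1+|\eta|)\prod_{p\in S}p^{k_p'}.\tag{5}$$

## 5. The period

Let $\varphi_i\in\Pi_i$ have Whittaker function $\prod_vW_{i,v}$, with normalized spherical factors outside $S$. Let $\Phi=\otimes\Phi_v$, with $\Phi_p=1_{\mathbb Z_p^n}$ outside $S$. Put
$$Z=\prod_{v\in S\cup\{\infty\}}\|W_{1,v}\|^2\cdot\int_{\mathbb A^n}|\Phi|.$$
For $\frac12\le M\le Q^{n^2}$ let $D=Q^{n^2/2}/M$. Define
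$$\mathcal X=\{g\in G(\mathbb Q)\backslash G(\mathbb A):1\le M|\det g|\le2^{n+1}\},\qquad d\mu_i=Z^{-1}|\varphi_i|^2|\det g|\,dg\ \text{ on }\mathcal X.$$
The next lemma is an analogue of Siegel's mean value theorem for these measures.

**Lemma 5.** *Let $\Xi\ge0$ be a function on $\{|x_\infty|\le Q^{O(1)}\}\times\hat{\mathbb Z}^n$ depending only on the components in $S\cup\{\infty\}$, extended by zero. Then*
$$\int_{\mathcal X}\Theta_\Xi\,d\mu_1\preccurlyeq\int\Xi\Big/\int|\Phi|.$$
*The same holds for $\mu_2$ if, on the support of $\Xi$, the 2-adic component lies in $\mathbb Z_2^\times(e_n+\mathcal L_2)$.*

*Proof.* Insert a factor $|\det g|^\varepsilon$, at a cost $\preccurlyeq1$. Extend the integral to $G(\mathbb Q)\backslash G(\mathbb A)$ and unfold it to $P(\mathbb Q)\backslash G(\mathbb A)$. Then apply Parseval's identity along $Y_n,\dots,Y_2$ in turn, as in the usual Rankin–Selberg unfolding.

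At each step the constant term vanishes. For $\varphi_1$ this is cuspidality. For $\varphi_2$ it is Lemma 2(b), because the 2-adic component of $g$ lies in $\mathbb Z_2^\times PJ$. All integrands are nonnegative. We obtain
$$Z^{-1}L^S(1+\varepsilon,\Pi_i\times\tilde\Pi_i)\int|W_i(g)|^2\,\Xi(e_ng)\,|\det g|^{1+\varepsilon}dg,$$
where the integral is over $N\backslash G$ at the places in $S\cup\{\infty\}$.

By (F1), (F3) and the Iwasawa decomposition, it remains to show that
$$\int_{N\backslash P}|W_i(pk)|^2|\det p|^\varepsilon\,dp\preccurlyeq\|W_i\|^2$$
for $k$ in the standard maximal compact subgroup. Let $y=\operatorname{diag}(y_1,\dots,y_{n-1},1)$ be the diagonal part of $p$.

At a finite place, $W_i$ is invariant under a principal congruence subgroup. Its level bounds $|y_j/y_{j+1}|$ on the support of $W_i$. The product of these levels is $Q^{O(1)}$.

At infinity, differentiation along a compact conjugate of $E_{j,j+1}$ multiplies $W_i(pk)$ by $2\pi i\,y_j/y_{j+1}$. So the integral with weight $|\det p|^2$ is bounded by the square of a fixed Sobolev norm. By (3) this is $\ll T^{O(1)}\|W_i\|^2$. Hölder's inequality finishes the proof. ∎

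Choose a smooth $V$ supported in $[1,2]$, with bounded derivatives, such that $\tilde V(s)=\int V(y)y^{1-s}d^\times y$ vanishes at the poles of $L^S$ and is $\gg1$ near $\frac12$. To do this, start from a fixed positive bump function. For each pole $s_0$, apply the differential operator which multiplies $\tilde V(s)$ by $1-(s-\frac12)/(s_0-\frac12)$. Put
$$I(M)=\frac1Z\int_{G(\mathbb Q)\backslash G(\mathbb A)}\varphi_1\overline{\varphi_2}(g)\,\Theta_\Phi(g)\,V(M|\det g|)\,|\det g|\,dg.$$
This converges absolutely by Lemma 5.

**Lemma 6.** *Let $\kappa\ge1/Q$. Suppose that $|I(M)|^2\preccurlyeq\kappa D+\kappa^2$ for $\frac12\le M\le Q^{n^2}$. Then $L(\frac12)\preccurlyeq Q^{n^2/4}\kappa^{1/2}$.*

*Proof.* Let $\Sigma(M)=\sum_m\lambda(m)m^{-1}V(M/m)$. Polarizing the unfolding in Lemma 5, and using (1) and (F2), gives
$$I(M)=\int\Sigma(My)\,d\mathsf m(y).$$

Write $\Sigma(M)=\frac1{2\pi i}\int L^S(s)\tilde V(s)M^{s-1}ds$ and shift to $\Re s=-\varepsilon$. Lemma 3, Stirling's formula and (F3) give $\Sigma(M)\preccurlyeq Q^{n^2/2}/M$. Also $\Sigma(M)=0$ for $M<1$.

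Put $\Sigma_0(M)=\int\Sigma(My)\,d\mathsf m_0(y)$. It differs negligibly from $I(M)$, since $T\ge Q^\varepsilon$. For $M\le Q^{n^2}$ we thus have
$$M|\Sigma_0(M)|^2\preccurlyeq Q^{n^2/2}\min(\kappa+\kappa^2/D,\ D)\ll Q^{n^2/2}\kappa.$$
For larger $M$ we use $\Sigma_0(M)\preccurlyeq Q^{n^2/2}/M$. For $\Re s>0$,
$$\int_0^\infty\Sigma_0(M)M^{1-s}d^\times M=L^S(s)\,\tilde V(s)\int y^{s-1}d\mathsf m_0(y).$$
By (4) we conclude that $L^S(s)\preccurlyeq Q^{n^2/4}\kappa^{1/2}$ on the circle $|s-\frac12|=\varepsilon$.

It remains to restore the Euler factors in $S$. The mean of $\log|1-\alpha e^{z}|$ over $|z|=\varrho$ is nondecreasing in $\varrho$. For fixed $\varrho>0$ it is continuous in $\alpha\in\mathbb C$ and tends to $+\infty$ with $|\alpha|$. So it is $\ge-O_\varepsilon(1)$ whenever $\varrho\ge\varepsilon\log2$. Each Euler factor therefore contributes at most $O_\varepsilon(1)$ to the mean of $\log|L|$ on our circle. Since $\log|L|$ is subharmonic, the lemma follows. ∎

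Let $\mathcal L=\prod_{p\in S}\mathcal L_p\times\prod_{p\notin S}\mathbb Z_p^n$. For $g\in G(\mathbb A)$, embed $\mathbb Q^n$ in $\mathbb R^n$ by $x\mapsto xg_\infty\mathsf d$. The vectors with $xg_{\rm fin}\in\mathcal L$ form a lattice $\Lambda=\Lambda_g$. Those with $xg_{\rm fin}\in e_n+\mathcal L$ form a coset $\Lambda+\alpha$. On $\mathcal X$ the covolume of $\Lambda$ is $\asymp\Delta$, where by (2)
$$\Delta:=\frac{\det\mathsf d}{M\operatorname{vol}\mathcal L}=T^{n\varepsilon}D.$$
Put $\mathcal N_H=\#\{x\in\Lambda:|x|\le1/H\}$. Lemma 5 gives $\int(\mathcal N_H-1)\,d\mu_1\preccurlyeq H^{-n}$.

**Lemma 7.** *Let $1\le H\le Q^{O(1)}$ and $a,k>0$. Let $E,A,\mathcal K\ge0$ be functions on $\mathcal X$ with*
$$E\ll A,\qquad E^2\preccurlyeq aA+\mathcal N_H\mathcal K,\qquad\int A\,d\mu_i\preccurlyeq1\ \ (i=1,2),\qquad\int\mathcal K\,d\mu_1\preccurlyeq k.$$
*Then*
$$\Big(\int E\,\sqrt{d\mu_1d\mu_2}\Big)^2\preccurlyeq\Delta(a+k)+aH^{-n}+(kH^{-n})^{1/2}.$$

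*Proof.* Let $X$ be a large fixed power of $Q$, and put $A^+=X^{-n}\#\{x\in\Lambda+\alpha:|x|\le X\}$. By Lemma 5, $\int A^+d\mu_2\preccurlyeq1$. By Cauchy–Schwarz it suffices to bound $\int E^2/(A+A^+)\,d\mu_1$.

Where $\mathcal N_H=1$, all successive minima of $\Lambda$ are $\ll\Delta H^{n-1}$, so $A^+\gg1/\Delta$. This region contributes $\preccurlyeq\Delta(a+k)$.

On the remaining region, both $1$ and $\mathcal N_H$ are at most $2(\mathcal N_H-1)$, so they have integral $\preccurlyeq H^{-n}$. Since $E\ll A$, we have $E^2/A\preccurlyeq a+(\mathcal N_H\mathcal K)^{1/2}$. Cauchy–Schwarz gives the last two terms. ∎

## 6. An exponential sum over a lattice

In this section $\Lambda\subset\mathbb R^n$ is any lattice, with dual $\Lambda^*$. We will use
$$\frac1{\operatorname{covol}\Lambda}\sum_{m\in\Lambda^*}(1+|m|/H)^{-n-1}\ll H^n\mathcal N_H.\tag{6}$$
To see this, majorize the unit ball by a nonnegative Schwartz function whose Fourier transform is supported in the unit ball. Poisson summation then shows that any ball of radius $H$ contains $\ll H^n\mathcal N_H\operatorname{covol}\Lambda$ points of $\Lambda^*$.

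Let $q\ge1$, let $\alpha\in q^{-1}\Lambda$, and let $\beta$ be a character of $q^{-1}\Lambda/q\Lambda$. Give the group $\mathcal C=\mathbb R_{>0}\times\prod_{p\mid q}\mathbb Z_p^\times$ the measure $d^\times t\,du$, where $du$ has mass one. On $\mathcal C$ define
$$\vartheta(t,u)=\sum_{x\in\Lambda+u\alpha}U(x/t-v)\,e(\langle x,\eta\rangle/t)\,\beta(u^{-1}x).$$
For $H\ge1$ put
$$A_H=\int_{1/(2H)}^{2/H}\int\sum_{x\in\Lambda+u\alpha}U(x/t-v)\,du\,d^\times t,$$
$$\mathcal K_H=\sum_{z\in\Lambda,\ 0<|z|\le8H}\big(1+|\langle z,\eta\rangle|/H\big)^{-1/2}\big(\operatorname{ord}\beta(z)\big)^{-1/2}.$$
Here $\operatorname{ord}$ denotes the order of a root of unity.

**Proposition 8.** *Let $\omega$ be a unitary character of $\mathcal C$. Let $w(t)$ be smooth and supported in $[1,2]$, with $w,w'\ll1$. Let $\mathcal P$ be a nonempty set of primes in $[H,2H]$ not dividing $q$. Then $E=|\int_{\mathcal C}\omega w\vartheta|$ satisfies $E\ll A_1$ and*
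$$E^2\ll\frac{A_1}{|\mathcal P|}+A_H+q^\varepsilon(\mathcal N_1\mathcal K_1+\mathcal N_H\mathcal K_H).$$

*Proof.* The first bound is trivial. Put $F=w\vartheta$. Substitute $(t,u)\mapsto(at,au)$, average over $a\in\mathcal P$, and apply Cauchy–Schwarz. This gives
$$E^2\ll\frac1{|\mathcal P|^2}\sum_{a,b\in\mathcal P}|\Gamma(a,b)|,\qquad\Gamma(a,b)=\int_{\mathcal C}F(at,au)\overline{F(bt,bu)}.$$
We claim that for coprime integers $a,b\in[H,2H]$, both prime to $q$,
$$\Gamma(a,b)\ll A_H+q^\varepsilon\mathcal N_H\mathcal K_H.\tag{7}$$
This suffices, because $\Gamma(a,a)=\Gamma(1,1)$ is covered by the case $H=1$.

In $\Gamma(a,b)$ we have $1/(2H)\le t\le2/H$. Expand the two sums, over $x\in\Lambda+au\alpha$ and $y\in\Lambda+bu\alpha$. Choose integers with $bb'-aa'=1$, and put
$$z=bx-ay\in\Lambda,\qquad h=b'y-a'x\in\Lambda+u\alpha.$$
This change of variables is a bijection, with inverse $x=ah+b'z$, $y=bh+a'z$. The support of $U$ forces $|z|\le2abt\le8H$. The product of the phases is
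$$e\Big(\frac{\langle z,\eta\rangle}{abt}\Big)\,\beta\big((abu)^{-1}z\big),$$
which does not depend on $h$.

The terms with $z=0$ have $x/(at)=h/t$, and they contribute $\ll A_H$.

For $z\ne0$ put $G_t(\zeta)=U(\zeta)U(\zeta-z/(abt))$. By Poisson summation, the sum over $h$ is
$$\sum_hG_t\Big(\frac{h+b'z/a}t-v\Big)=\frac{t^n}{\operatorname{covol}\Lambda}\sum_{m\in\Lambda^*}\hat G_t(tm)\,e\big(\langle m,\ u\alpha+b'z/a-tv\rangle\big).$$
For fixed $z$ and $m$, the integrals over $u$ and $t$ separate.

The integral over $u$ is the average of $e(u\langle m,\alpha\rangle)\,\beta((abu)^{-1}z)$. This is a normalized Kloosterman sum modulo $q$. By Weil's bound it is $\ll q^\varepsilon(\operatorname{ord}\beta(z))^{-1/2}$, uniformly in $m$.

In the other integral put $t=\tau/H$. The phase has second derivative $\asymp|\langle z,\eta\rangle|/H$ in $\tau$, whatever $m$ is. The amplitude and its derivative are $\ll H^{-n}(1+|m|/H)^{-n-1}$. The second derivative test saves a factor $(1+|\langle z,\eta\rangle|/H)^{1/2}$.

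Summing over $m$ by (6), and then over $z$, proves (7). ∎

## 7. Proof of Theorem A

Let $q=\prod_{p\in S}p^{k_p}$. For $g\in\mathcal X$ take $\Lambda$ and $\alpha$ as in Section 5. Put $\beta(x)=\prod_{p\in S}\psi_p(-xg_pc_p)$, where $c_p$ is the column $c$ of Section 3. We have $qe_n\in\mathcal L_p$ and $qc_p\in\mathcal L_p^*$, so these data are as required in Section 6. For the central element $z=(t^{-1},u^{-1})$, the value $\Theta_\Phi(zg)$ equals $\vartheta(t,u)$ up to a constant of modulus one.

In $I(M)$ replace $g$ by $zg$. Average over $u$, and over $t\in[1,2]$ against a smooth probability density $w_0$. The product $\varphi_1\overline{\varphi_2}$ transforms by a unitary character $\omega(t,u)$. Hence
$$|I(M)|\le\int_{\mathcal X}E\,\sqrt{d\mu_1d\mu_2},$$
where $E$ is as in Proposition 8 with $w(t)=w_0(t)t^{-n}V(Mt^{-n}|\det g|)$.

Both $A_H$ and $\mathcal K_H$ have the form $\Theta_\Xi$. Lemma 5 gives
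$$\int A_H\,d\mu_i\preccurlyeq H^{-n}\quad(i=1,2),\qquad\int\mathcal K_H\,d\mu_1\preccurlyeq H^nR_0^{-1/2}.$$
For the second bound, the archimedean integral is $\ll H^n(1+|\eta|)^{-1/2}$. At the finite places, $\prod_p\psi_p(x_pc_p)$ is uniformly distributed on the $q'$-th roots of unity as $x$ ranges over $\mathcal L$, where $q'=\prod p^{k_p'}$. So the mean of $\operatorname{ord}^{-1/2}$ is $\preccurlyeq q'^{-1/2}$.

Put $\kappa=R_0^{-1/(2n+2)}$ and $H=Q^\varepsilon/\kappa$. Let $\mathcal P$ consist of all primes in $[H,2H]$ outside $S$, so that $|\mathcal P|\gg H/\log H$. By a covering argument $\mathcal N_1\ll H^n\mathcal N_H$. So Proposition 8 supplies the hypotheses of Lemma 7, with
$$A=A_1,\qquad a=H^{-1},\qquad\mathcal K=A_H+H^n\mathcal K_1+\mathcal K_H,\qquad k=H^{-n}+H^nR_0^{-1/2}\preccurlyeq\kappa.$$
Since $n\ge3$, we obtain
$$|I(M)|^2\preccurlyeq\kappa D+\kappa^{(n+1)/2}\le\kappa D+\kappa^2.$$

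Lemma 6 now gives
$$L(\tfrac12)\preccurlyeq Q^{n^2/4}R_0^{-1/(4n+4)}.$$
On the other hand, (5) and convexity give
$$L(\tfrac12)\preccurlyeq Q^{n^2/4}(R_0/R)^{1/4}.$$
The geometric mean of these bounds, with weights $\frac{n+1}{n+2}$ and $\frac1{n+2}$, is $Q^{n^2/4}R^{-1/(4n+8)}$. ∎

## 8. Proof of Theorem B

Now $q$ is the modulus of $\chi$, and $\Pi_1=\pi\otimes\chi$. Fix a finite set $S_0\ni2$ containing the ramified primes of $\pi$ and $\sigma$. Absorbing the part of $\chi$ at $S_0$ into $\pi$, we may assume that $q$ is prime to $S_0$.

At $S_0$ and $\infty$ use the data of Sections 3 and 4, with fixed $r_p$ and with $T=q^{2\varepsilon}$. Let $S=S_0\cup\{p\mid q\}$, and put $r_p=0$ for $p\mid q$. Then $Q=q^{1+O(\varepsilon)}$.

### Local data at $p\mid q$

Use the notation of Section 3 with $\rho=1$. The group $K=\mathfrak g_0^\times$ has quotient $K/G_{0+}=\bar G=\mathrm{GL}_n(\mathbb F_p)$. It acts on $\mathcal M_p/p\mathcal M_p=\mathbb F_p^n$, where $\mathcal M_p=e_n\mathfrak g_0$ has volume $p^{-n(n-1)/2}$. Let $J$ be the inverse image of the unipotent group $\bar N$.

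The first paragraph of the proof of Lemma 1 applies with $r=0$. Averaging over $N\cap K$ against $\bar\psi$ then gives $J$-eigenvectors $W_1,W_2$, with $W_i(1)=1$ and with the same generic character.

Lemma 2 also holds, with the same proof. Indeed, the entries of $J-1$ above the diagonal have $\nu\ge0$ and the others have $\nu>0$, which is the duality used there. So (1) holds with $\Phi_p=1_{e_n+p\mathcal M_p}$. The Euler factor at $p$ is trivial and the conductor exponent is $n^2$. Hence Lemmas 5 and 6 remain valid.

The $G_{0+}$-fixed vectors in an unramified principal series form the space of functions on flags in $\mathbb F_p^n$. Its only generic constituent is the Steinberg representation $\mathrm{St}$, which occurs once. So the $K$-spans of $W_1,W_2$ are
$$\mathcal V_1=\mathrm{St}\otimes(\chi_p\circ\det),\qquad\mathcal V_2=\mathrm{St}.$$
They are non-isomorphic, and have dimension $p^{n(n-1)/2}$. Scale their inner products so that the $W_i$ are unit vectors.

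For $x\in\mathbb F_p^n$ define an operator $\mathcal V_1\to\mathcal V_2$ by
$$\mathcal A(x)=\sum_{k\in\bar G/\bar N:\ xk=e_n}\langle\,\cdot\,,kW_1\rangle\,kW_2.$$
Then $\mathcal A(0)=0$ and $\mathcal A(xk)=k^{-1}\mathcal A(x)k$. In particular, for $\lambda\in\mathbb F_p^\times$, $\mathcal A(\lambda x)$ is $\mathcal A(x)$ times a unimodular scalar depending only on $\lambda$.

The vectors $kW_i$, for $k\in\bar P/\bar N$, have disjoint supports on $P$, so they are orthonormal. Thus for $x\ne0$, the operator $\mathcal A(x)$ is a partial isometry of rank $d=|\bar P/\bar N|$.

**Lemma 9.** *For $z\ne0$ and any column $m$, we have in operator norm*
$$\Big\|\sum_{x\in\mathbb F_p^n}\mathcal A(x)^*\mathcal A(x+z)\,e(xm/p)\Big\|\ll p^{n-1/2}.$$

*Proof. The case $m\ne0$.* The line through $z$ contributes $O(p)$. Divide the other $x$ among the $O(p^{n-2})$ planes containing $z$. The planes on which $m$ vanishes contribute $O(p^{n-1})$ in total.

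In any other plane, with basis $y,z$, write $x=\lambda(y+hz)$ and $x+z=\lambda(y+h'z)$, so that $\lambda=1/(h'-h)$. By homogeneity the plane contributes
$$\sum_{h\ne h'}\mathcal A(y+hz)^*\mathcal A(y+h'z)\,k(h,h'),\qquad k(h,h')=e\Big(\frac{(a+bh)(h'-h)^{-1}}p\Big),$$
where $(a,b)=(ym,zm)\ne(0,0)$. The norm of this sum is at most $p$ times the norm of the scalar matrix $k$, taken with zero diagonal.

If $b=0$, then $k$ is an additive convolution, and its eigenvalues are Kloosterman sums. If $b\ne0$, translate $h,h'$ to make $a=0$. Apart from one row and one column, $k$ is then a multiplicative convolution. Its eigenvalues are $\sum_{t\ne0,1}\theta(t)e(b(t-1)^{-1}/p)$, for characters $\theta$ of $\mathbb F_p^\times$. In both cases Weil's bound gives $\|k\|\ll p^{1/2}$, as required.

*The case $m=0$.* Put $\hat{\mathcal A}(l)=\sum_x\mathcal A(x)e(-xl/p)$. This operator intertwines the stabilizer $\bar P_l$ of the column $l$. In particular $\hat{\mathcal A}(0)=0$.

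For $l\ne0$ we claim that $\dim\operatorname{Hom}_{\bar P_l}(\mathcal V_1,\mathcal V_2)\le1$. An intertwiner is given by a function on pairs of flags which transforms under $\bar P_l$ by $\chi_p^{\pm1}\circ\det$. Given a pair of flags, choose a basis adapted to both in which $l$ has as few nonzero coordinates as possible.

If some coordinate vanishes, scaling that basis vector fixes $l$ and both flags, with arbitrary determinant. The function then vanishes at this pair. If no coordinate vanishes, the flags are opposite, since a root subgroup fixing both would remove a coordinate. The pairs of this last kind form a single $\bar P_l$-orbit. This proves the claim.

Both $\mathcal V_i$ are generic, so both contain the irreducible Gelfand–Graev representation of $\bar P_l$, which has dimension $d$. Hence $\hat{\mathcal A}(l)$ is a multiple of a partial isometry of rank $d$. By equivariance its norm is independent of $l\neq0$. Plancherel's formula then gives $\|\hat{\mathcal A}(l)\|^2=p^n$.

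Our sum equals $p^{-n}\sum_l\hat{\mathcal A}(l)^*\hat{\mathcal A}(l)\,e(zl/p)$. The product $\hat{\mathcal A}(l)^*\hat{\mathcal A}(l)$ is unchanged when $l$ is scaled. Averaging over scalars replaces $e(zl/p)$ by $-1/(p-1)$ unless $zl=0$. So the norm is $O(p^{n-1})$. ∎

### The global estimate

From now on $\mathcal V_i$ and $\mathcal A$ denote the tensor products over $p\mid q$. Each $W\in\mathcal V_i$ gives an automorphic form $\varphi_i^W$, with the other local components unchanged. Define $\vec\varphi_i(g)\in\mathcal V_i$ by $\varphi_i^W(g)=\langle W,\vec\varphi_i(g)\rangle$.

Let $\Phi'$ be $\Phi$ with the factors at $p\mid q$ replaced by $1_{\mathcal M_p}$. Thus $\int|\Phi'|=q^n\int|\Phi|$. In $I(M)$ replace $g$ by $gk$, and average over $k\in\prod_{p\mid q}K$. Since $|\bar N|/|\bar G|\asymp p^{-n}/\dim\mathrm{St}$, we get
$$|I(M)|\preccurlyeq\int_{\mathcal X}E\,\sqrt{d\mu_1d\mu_2},\qquad E(g)=\Big\|\sum_{x\in\mathbb Q^n}\Phi'(xg)\,\mathcal A(xg)\Big\|,$$
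where now
$$d\mu_i=\frac{\|\vec\varphi_i(g)\|^2}{q^nZ\dim\mathcal V_i}\,|\det g|\,dg.$$

The quantity $\|\vec\varphi_i\|^2/\dim\mathcal V_i$ is the mean of $|\varphi_i^W|^2$ over an orthonormal basis. At $p\mid q$, the proof of Lemma 5 uses only the level and the norm of the vector. So Lemma 5 holds for the new measures, with $\Phi'$ in place of $\Phi$. Hence Lemma 7 also holds, with $\Lambda$ defined using $\mathcal L_p=\mathcal M_p$ at $p\mid q$. Now $\Delta=Dq^{-n/2+O(\varepsilon)}$.

Put $A=\Theta_{|\Phi'|}$. Choose $\alpha$ to lie in $p\mathcal M_p$ at each $p\mid q$. Then
$$E=\Big\|\sum_{x\in\Lambda}U_0(x)\,\theta(x)\,\mathcal A_1(x)\otimes\mathcal A_2(x)\Big\|.$$
Here $U_0$ is a translate of $U$, and $\theta$ is a character of $\Lambda$. The operator $\mathcal A_j$ is the product over $p\mid q_j$, and it is periodic modulo $q_j\Lambda$.

Split the sum into classes modulo $q_1\Lambda$, discard the contraction $\mathcal A_1$, and apply Cauchy–Schwarz. This gives
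$$E^2\le q_1^n\sum_{z\in\Lambda}\Big\|\sum_{x\in\Lambda}U_0(x)U_0(x+q_1z)\,\mathcal A_2(x)^*\mathcal A_2(x+q_1z)\Big\|.$$
Only $|z|\le2/q_1$ contribute, and the term $z=0$ is $\ll A$.

Let $(z,q_2)$ be the product of the primes $p\mid q_2$ with $z\in p\Lambda$. By Lemma 9, the normalized Fourier coefficients of $\mathcal A_2(x)^*\mathcal A_2(x+q_1z)$ modulo $q_2\Lambda$ have norm $\preccurlyeq q_2^{-1/2}(z,q_2)^{1/2}$. Poisson summation and (6) with $H=q_2$ give
$$E^2\preccurlyeq q_1^nA+\mathcal N_{q_2}\mathcal K,\qquad\mathcal K=q^nq_2^{-1/2}\sum_{z\in\Lambda,\ 0<|z|\le2/q_1}(z,q_2)^{1/2}.$$

By Lemma 5, $\int\mathcal K\,d\mu_1\preccurlyeq q_2^{n-1/2}$. Apply Lemma 7 with $H=q_2$, $a=q_1^n$ and $k=q_2^{n-1/2}$. It gives
$$|I(M)|^2\preccurlyeq D\big(Y^{-1}+Yq_2^{-1/2}\big)+Y^{-2}+q_2^{-1/4}.$$
Lemma 6, with $\kappa=Y^{-1}+Yq_2^{-1/2}+q_2^{-1/8}$, proves the first assertion.

Suppose finally that all prime factors of $q$ are at most $q^{1/(8n)}$. Moving one prime from $q_1$ to $q_2$ multiplies $Y$ by at most $q^{1/8}$. So some factorization has $q^{1/16}\le Y\le q^{3/16}$. Then $q_2\ge q^{1/2}$, and each of the three terms in the theorem is at most $q^{-1/32}$. Taking $\sigma=1\boxplus\dots\boxplus1$ gives the bound for $L(\frac12,\pi\times\chi)$. ∎
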